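\documentclass[11pt,reqno]{amsart}

\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{microtype}
\usepackage{mathtools}
\usepackage[dvipsnames]{xcolor}
\usepackage[colorlinks=true,linkcolor=NavyBlue,citecolor=NavyBlue,urlcolor=NavyBlue]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{problem}[theorem]{Problem}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\R}{\mathbb{R}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\norm}[1]{\left\lVert #1 \right\rVert}

\numberwithin{equation}{section}

\title[The threshold for almost equilateral sets is $\sqrt2$]{The threshold for exponentially large almost equilateral sets is $\sqrt2$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The distortion of a finite subset of a normed space is its largest distance divided by its smallest. A long-standing problem asks whether, for each $\alpha>1$, all $n$-dimensional normed spaces contain exponentially large sets of distortion at most $\alpha$. We show that the answer is negative for every $\alpha<\sqrt2$. Specifically, we construct $n$-dimensional spaces in which a set of distortion at most $\sqrt2-\eps$ has no more than $\exp(n^{1-c\eps})$ points. Bourgain, and later Arias-de-Reyna, Ball, and Villa, showed that the answer is positive for $\alpha>\sqrt2$, so $\sqrt2$ is the exact threshold. We also prove a lower bound of $\exp(n^{c(\alpha)})$ points, valid in all spaces and for all $\alpha>1$.
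\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

The \emph{distortion} of a finite subset $S$ of a normed space $X$ is the ratio of the largest to the smallest distance between distinct points of $S$. For $\alpha\ge1$, let $e_\alpha(X)$ be the largest size of a subset of $X$ with distortion at most $\alpha$. Sets of distortion $1$ are called \emph{equilateral}, and $e(X)=e_1(X)$ is the \emph{equilateral dimension} of $X$.

\subsection{The almost equilateral set problem}
Equilateral sets can be small even in classical spaces. Kusner \cite{Guy} conjectured that $e(\ell_p^n)=n+1$ for $1<p<\infty$. By work of Swanepoel \cite{Swanepoel}, Ge, Xu, and Zhou \cite{GXZ}, Chalmers \cite{Chalmers}, and Xiong \cite{Xiong}, this is true in all dimensions exactly when $2\le p\le4$. For every finite $p$, one still has $e(\ell_p^n)=O_p(n\log n)$ \cite{GXZ}.

In contrast, $e_\alpha(\ell_p^n)$ is exponential in $n$ for every fixed $\alpha>1$. No faster growth is possible, since comparing volumes gives $e_\alpha(X)\le(2\alpha+1)^n$ whenever $\dim X=n$. It is natural to ask whether all normed spaces behave this way.

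\begin{problem}\label{prob:main}
Given $\alpha>1$, is there a constant $c(\alpha)>0$ such that $e_\alpha(X)\ge\exp(c(\alpha)n)$ for every $n$-dimensional normed space $X$?
\end{problem}

This question was studied by Arias-de-Reyna, Ball, and Villa \cite{ABV}, and Ostrovskii and Randrianantoanina \cite[Section~2.2]{OR} record it as a long-standing open problem. Positive answers are known in the following cases.
\begin{itemize}
    \item For spaces with a $1$-subsymmetric basis, Bastero, Bernu\'es, and Kalton \cite{BBK} proved the bound for all $\alpha>1$. See \cite{BB,BPS} for further classes.
    \item For uniformly convex spaces, it holds for all $\alpha>1$, with a constant that also depends on the modulus of convexity \cite{ABV}.
    \item For arbitrary spaces and $\alpha>2$, it follows by taking a maximal $(2/\alpha)$-separated subset of the unit ball.
    \item For arbitrary spaces and $\alpha>\sqrt2$, it was proved by Bourgain (see \cite[Theorem~4.3]{FL}). Arias-de-Reyna, Ball, and Villa \cite{ABV} gave another proof, which yields (see \cite[Section~2.2]{OR})
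    \begin{equation}\label{eq:ABV}
    e_\alpha(X)\ge\frac14\left(\frac{\alpha^2}{2\sqrt{\alpha^2-1}}\right)^n.
    \end{equation}
\end{itemize}
This left Problem~\ref{prob:main} open for $1<\alpha\le\sqrt2$.

\subsection{Main result}
We answer Problem~\ref{prob:main} in the negative, and show that the constant $\sqrt2$ cannot be lowered at all.

\begin{theorem}\label{thm:main}
There is an absolute constant $c>0$ with the following property. For every $0<\eps<\sqrt2-1$ and all sufficiently large $n$, there is an $n$-dimensional normed space $X$ with
\[e_{\sqrt2-\eps}(X)\le\exp\left(n^{1-c\eps}\right).\]
\end{theorem}

In particular, the same bound holds for $e(Y)$ whenever $Y$ is within Banach--Mazur distance $\sqrt2-\eps$ of $X$. The next theorem shows that a bound of stretched exponential form is the best one can hope for.

\begin{theorem}\label{thm:lower}
For every $\alpha>1$, there is $c(\alpha)>0$ such that $e_\alpha(X)\ge\exp(n^{c(\alpha)})$ for every normed space $X$ of sufficiently large dimension $n$.
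\end{theorem}

Together with \eqref{eq:ABV}, these theorems settle Problem~\ref{prob:main} for every $\alpha\ne\sqrt2$. We do not decide the endpoint.

\begin{corollary}\label{cor:threshold}
Fix $\alpha>1$, and let $e_\alpha(n)$ be the minimum of $e_\alpha(X)$ over all $n$-dimensional normed spaces. If $\alpha>\sqrt2$, then $\log e_\alpha(n)=\Theta(n)$. If $\alpha<\sqrt2$, then there are constants $0<a<b<1$ such that $n^a\le\log e_\alpha(n)\le n^b$ for all large $n$.
\end{corollary}

Here is the idea behind Theorem~\ref{thm:main}. Start with the maximum of a large but subexponential number of random linear functionals, normalized to agree with the Euclidean norm on typical vectors. Among exponentially many random unit vectors, a typical pair is then at distance about $\sqrt2$, while some rare pair is at distance at least about $2$. This norm is not yet a counterexample, because one can choose points on each of which a few functionals are unusually large. We call such values \emph{spikes}. To deal with them, we only use sums of functionals along certain patterns in random graphs. Spikes can fill three units of weight of a pattern for a rare pair, but only about two units for a typical pair, and $3/2>\sqrt2$.

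The use of random normed spaces as counterexamples goes back to Gluskin \cite{Gluskin}. The property of random graphs that we exploit, that small sets are sparse although all large sets contain edges, is the one used by Erd\H{o}s \cite{Erdos} for graphs of large girth and chromatic number. The proof of Theorem~\ref{thm:lower} is a variant of the Alon--Milman dichotomy \cite{AM}, which applied directly gives $\exp(\exp(c(\alpha)\sqrt{\log n}))$ points. It uses Talagrand's random selection argument \cite{Talagrand} and James's blocking argument \cite{James}.

\section{Normed space construction}\label{sec:construction}
Fix an integer $d\ge100$ and put $\delta=d^{-2}$. In Sections~\ref{sec:construction}--\ref{sec:existence}, $n$ is sufficiently large in terms of $d$, and asymptotic notation refers to $n\to\infty$ with $d$ fixed. Logarithms are natural. Define
\[L=\lfloor n^{1/(100d)}\rfloor,\qquad N=\lceil\exp(n/L^{3d+3})\rceil,\qquad k=\log N,\qquad s=\left\lceil\frac nk\log^2n\right\rceil,\]
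and, for $1\le j\le d$,
\[b_j=L^{3j+1},\qquad p_j=N^{-L^2/b_j},\qquad R=\lceil p_1^{-2}\rceil,\qquad M=\frac{\delta^2n}{3L}.\]
Since $k\sim n/L^{3d+3}$, direct substitution gives
\begin{equation}\label{eq:sizes}
4b_d\le s\le n^{1/25},\qquad M\ge n^{9/10},\qquad k\ge\log(1/p_j)\ge n^{9/10},\qquad n\le R\le N/3,
\end{equation}
as well as
\begin{equation}\label{eq:budget}
kb_d+\frac{ks}{L^2}+s\log(3R+1)=O\left(\frac{n\log^2n}{L^2}\right)=o(M).
\end{equation}

\subsection{Coordinates}
We will choose vectors $w_1,\ldots,w_N\in\R^n$. The elements of $[N]=\{1,\ldots,N\}$ are called \emph{indices}. For $x\in\R^n$, write $x(l)=\langle w_l,x\rangle$, and define the set of \emph{spikes} of $x$ by
\[A(x)=\{l\in[N]\colon |x(l)|>\norm{x}_2+\delta\}.\]
Let $\B$ be the closed Euclidean unit ball. We call a set \emph{separated} if it lies in $\B$ and its points have pairwise Euclidean distances at least $\sqrt2(1-2\delta)$.

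\subsection{Towers}
We will also choose a $3$-uniform hypergraph $G_1$ and graphs $G_2,\ldots,G_d$, all with vertex set $[N]$. A \emph{star} is a pair $(I_0,I_1)$ such that $I_0=\{o\}$ is a singleton and $I_1$ is a union of $b_1$ disjoint pairs $\{l,l'\}$, for each of which $\{o,l,l'\}$ is an edge of $G_1$.

A \emph{tower} is a sequence $\tau=(I_0,\ldots,I_d)$ of disjoint sets of indices such that $(I_0,I_1)$ is a star and, for $2\le j\le d$, the set $I_j$ consists of $b_j$ indices, each adjacent in $G_j$ to all of $I_0\cup\dots\cup I_{j-1}$. Note that $|I_0\cup\dots\cup I_j|\le3b_j\le n$ for $j\ge1$.

The \emph{weight} $\omega_\tau(l)$ of an index $l$ is $1$ if $l\in I_0$, is $1/b_j$ if $l\in I_j$ with $j\ge1$, and is $0$ otherwise. Thus the star has total weight $3$, each later level has weight $1$, and the whole tower has weight $d+2$.

\subsection{Full construction}
We choose the vectors $w_l$ and the (hyper)graphs $G_j$ so that the following five properties hold. Section~\ref{sec:existence} shows that this is possible.
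\begin{enumerate}
\item[(P1)] For every $l$, we have $\norm{w_l}_2^2\le n/k$.
\item[(P2)] If $2\le m\le n$ and $x_1,\ldots,x_m\in\B$, then $\bigl|\bigcup_{i,i'}A(x_i-x_{i'})\bigr|\le ms/2$. In particular, $|A(x)|\le s$ for every $x\in\B$.
\item[(P3)] For each $j$, a set $U$ of at most $n$ indices contains at most $2|U|b_j/L^2$ edges of $G_j$.
\item[(P4)] If $\{o\},U,U'$ are disjoint sets of indices with $|U|=|U'|=R$, then $\{o,l,l'\}$ is an edge of $G_1$ for more than $4sR$ pairs $(l,l')\in U\times U'$.
\item[(P5)] Let $2\le j\le d$, let $F$ be a set of at most $3b_{j-1}$ indices, and let $P,P'$ be separated sets with at least $N$ points each. Then more than $n$ indices $l\notin F$ are adjacent in $G_j$ to all of $F$ and satisfy
\[\max_{x\in P}x(l)\ge1-4\delta\qquad\text{and}\qquad\min_{y\in P'}y(l)\le-1+4\delta.\]
\end{enumerate}
Let $X$ be $\R^n$ with the norm
\[\norm{x}_X=\max\left\{\norm{x}_2,\ \max_\tau\sum_{l=1}^N\omega_\tau(l)\,|x(l)|\right\},\]
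where $\tau$ ranges over all towers. By (P1),
\begin{equation}\label{eq:equivalence}
\norm{x}_2\le\norm{x}_X\le(d+2)\sqrt n\,\norm{x}_2.
\end{equation}

\section{Pairwise distance estimates}\label{sec:distances}
We now show that a large subset of $X$ must contain both a long and a short distance. We first reduce to separated sets, then find the two distances, and finally compare them.

\subsection{Reduction to separated sets}

\begin{lemma}\label{lem:separated}
Let $S\subset X$ have distortion at most $2$ and at least $n^{2n/L}$ points. Then, after a translation and a dilation, $S$ has a separated subset with at least $e^M$ points.
\end{lemma}

\begin{proof}
Put $K=n/L$, and let $r(P)$ be the radius of the smallest Euclidean ball containing a set $P$. Among the subsets of $S$ with at least two points, choose $S_0$ to maximize $|S_0|/r(S_0)^K$. By \eqref{eq:equivalence}, the Euclidean distortion of $S$ is at most $n$, so $r(S)\le2n\,r(S_0)$. Hence $|S_0|\ge(2n)^{-K}|S|\ge e^K$. Translate and dilate so that the smallest ball containing $S_0$ is $\B$.

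Let $\theta=\sqrt{1-\delta^2}$. By the choice of $S_0$, the number of its points in any Euclidean ball of radius $\theta$ is at most
\begin{equation}\label{eq:small-ball}
\max\{1,\theta^K|S_0|\}\le e^{-\delta^2K/2}|S_0|.
\end{equation}
Let $S_1$ be a maximal separated subset of $\{x\in S_0\colon\norm{x}_2>1-\delta\}$. If $y\in S_0$ and $\norm{y}_2>1-\delta$, then some $x\in S_1$ satisfies $\norm{x-y}_2<\sqrt2(1-2\delta)$, and so
\[\langle x,y\rangle>(1-\delta)^2-(1-2\delta)^2\ge\delta.\]
With $u=x/\norm{x}_2$, this gives $\norm{y-\delta u}_2^2\le1-2\delta^2+\delta^2=\theta^2$. The remaining points of $S_0$ lie in $\theta\B$. Thus $|S_1|+1$ balls of radius $\theta$ cover $S_0$, and \eqref{eq:small-ball} gives $|S_1|\ge e^{\delta^2K/2}-1\ge e^M$.
\end{proof}

In the next two subsections, $S$ is a separated set with $|S|\ge e^M$, and $\Delta$ is its diameter in $X$. For $H\ge2$, we say that $S$ is \emph{$H$-confined} if there are $P\subset S$ and $U\subset[N]$ such that
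\begin{equation}\label{eq:confined}
|P|\ge\tfrac12e^{M/2},\qquad|U|\le3R,\qquad |x(l)|<H\ \text{ for all }x\in P\text{ and }l\notin U.
\end{equation}

\subsection{A long distance}
We build a tower one or two indices at a time. Along the way, we keep two large subsets of $S$ whose coordinates are far apart at every index chosen so far.

\begin{lemma}\label{lem:completion}
Let $P,P'\subset S$ have at least $e^{M/2}$ points each. Then every star extends to a tower $(I_0,\ldots,I_d)$ for which some $x\in P$ and $y\in P'$ satisfy $x(l)-y(l)\ge2-8\delta$ for all $l\in I_2\cup\dots\cup I_d$.
\end{lemma}

\begin{proof}
We fill $I_2,\ldots,I_d$ in this order. Each new index will shrink $P$ and $P'$ by a factor of at most $2N$. There are at most $3b_d$ steps, so by \eqref{eq:budget} both sets always have at least $2N$ points.

Suppose that the next index is to go into $I_j$. For each $l$, set
\[P_l=\{x\in P\colon x(l)\ge1-4\delta\},\qquad P'_l=\{y\in P'\colon y(l)\le-1+4\delta\}.\]
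Let $Q$ be obtained from $P$ by deleting all the sets $P_l$ with $|P_l|<|P|/(2N)$, and obtain $Q'$ from $P'$ in the same way. At least half of each set survives, so (P5) applies to $Q$, $Q'$, and $F=I_0\cup\dots\cup I_{j-1}$. It provides an unused index $l$, adjacent in $G_j$ to all of $F$, such that $P_l$ meets $Q$ and $P'_l$ meets $Q'$. These two sets were therefore not deleted, so $|P_l|\ge|P|/(2N)$ and $|P'_l|\ge|P'|/(2N)$. Add $l$ to $I_j$ and replace $P,P'$ by $P_l,P'_l$. Once the tower is complete, any $x\in P$ and $y\in P'$ will do.
\end{proof}

A star exists, since (P4) lets us choose its pairs one after another. Applying Lemma~\ref{lem:completion} with $P=P'=S$ gives
\begin{equation}\label{eq:base}
\Delta\ge\Delta_0\coloneqq(d-1)(2-8\delta).
\end{equation}
If $S$ is not confined, the star can be made to contribute as well.

\begin{lemma}\label{lem:long}
If $H\ge2$ and $S$ is not $H$-confined, then $\Delta\ge\Delta_0+3(H-2)$.
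\end{lemma}

\begin{proof}
For nonempty $P\subset S$, write $P[l]=\{x\in P\colon|x(l)|\ge H\}$. Call $l$ \emph{popular} for $P$ if $|P[l]|\ge|P|/(2N)$. Every $P\subset S$ with $|P|\ge e^{M/2}$ has more than $3R$ popular indices. Otherwise, deleting $P[l]$ for all unpopular $l$ would leave at least half of $P$, and this would give \eqref{eq:confined}.

Call $l$ \emph{heavy} for $P$ if $|x(l)|>2$ for more than half of the points $x\in P$. Each point has at most $s$ such coordinates by (P2), so $P$ has at most $2s$ heavy indices.

Choose an index $o$ that is popular but not heavy for $S$, and start with
\[P=S[o],\qquad P'=\{y\in S\colon|y(o)|\le2\}.\]
We now choose the $b_1$ pairs of a star with center $o$. The initial step and each later step shrink the two sets by a factor of at most $4N$, so by \eqref{eq:budget} they always have at least $e^{M/2}$ points.

At most $n\le R$ indices have been used at any stage. We can therefore find disjoint sets $U,U'$ of $R$ unused indices each, popular for $P$ and for $P'$, respectively. There are at most $4sR$ pairs $(l,l')\in U\times U'$ for which $l'$ is heavy for $P[l]$ or $l$ is heavy for $P'[l']$. By (P4), some other pair makes $\{o,l,l'\}$ an edge of $G_1$. Add this pair to the star, and replace $P$ and $P'$ by
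\[\{x\in P[l]\colon|x(l')|\le2\}\qquad\text{and}\qquad\{y\in P'[l']\colon|y(l)|\le2\}.\]

When the star is complete, $|x(l)-y(l)|\ge H-2$ for all of its indices $l$ and all $(x,y)\in P\times P'$. The star has weight $3$, so Lemma~\ref{lem:completion} gives a pair with $\norm{x-y}_X\ge3(H-2)+\Delta_0$.
\end{proof}

\subsection{A short distance}
Let $Z$ be a set of indices. We call $l\in Z$ \emph{critical in $Z$} if, for some $1\le j\le d$, it belongs to at least $\delta b_j$ edges of $G_j$ contained in $Z$. If $|Z|\le n$, then by (P3) the number of critical indices is at most
\begin{equation}\label{eq:critical}
\sum_{j=1}^d\frac{3\cdot2|Z|b_j/L^2}{\delta b_j}=\frac{6d|Z|}{\delta L^2}.
\end{equation}
This is small enough that many points of $S$ have the same critical spikes. The next lemma takes the difference of two such points.

\begin{lemma}\label{lem:pair}
If $S$ is $H$-confined, then there are distinct $x,y\in S$ such that $z=x-y$ has the following properties: $\norm{z}_2\le\sqrt2+\delta$, every $l\in A(z)$ satisfies $|z(l)|\le H+1$, and no index is critical in $A(z)$.
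\end{lemma}

\begin{proof}
Let $P$ and $U$ be as in \eqref{eq:confined}. We proceed in four steps.

\smallskip\noindent\emph{Step 1: a common core.}
For $x\in P$, let
\[C(x)=\{l\colon|x(l)|\ge H\}\cup\{l\colon l\text{ is critical in }A(x)\}\subset A(x).\]
The first set in the union is a subset of $U$ of size at most $s$. By \eqref{eq:critical} and \eqref{eq:budget}, the number of possibilities for $C(x)$ is at most
\[(3R+1)^s(N+1)^{6ds/(\delta L^2)}=e^{o(M)}.\]
Hence there is a set $C$ with $|C|\le s$ such that $C(x)=C$ for at least $e^{M/3}$ points of $P$.

\smallskip\noindent\emph{Step 2: a nearly regular Euclidean simplex.}
Let $T=s^5\le n^{1/5}$. Color each pair $\{x,y\}$ of these points by $\lfloor T\norm{x-y}_2^2\rfloor$, using at most $q=4T+1$ colors. By the standard bound in Ramsey's theorem, any $q^{qT}$ points include $T$ points whose pairs all have the same color. Since $q^{qT}=e^{o(M)}$, we obtain points $x_1,\ldots,x_T$ with $C(x_i)=C$ and a number $0\le\rho\le4$ such that
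\[\rho\le\norm{x_i-x_{i'}}_2^2\le\rho+1/T\qquad(i\ne i').\]
Let $\bar x$ be their centroid. We have
\[\norm{\bar x}_2^2+\frac1{T^2}\sum_{i<i'}\norm{x_i-x_{i'}}_2^2=\frac1T\sum_i\norm{x_i}_2^2\le1.\]
It follows that $\rho\le2T/(T-1)$, so all the distances $\norm{x_i-x_{i'}}_2$ are at most $\sqrt2+\delta$. Since the points are separated, it also follows that $\norm{\bar x}_2^2\le1-(1-1/T)(1-2\delta)^2\le4\delta$. In particular,
\begin{equation}\label{eq:centroid}
|\bar x(l)|\le2\sqrt\delta+\delta\le\tfrac1{10}\qquad\text{for all }l\notin A(\bar x).
\end{equation}

For real numbers $a_1,\ldots,a_T$ with sum zero,
\[\Bigl\lVert\sum_ia_ix_i\Bigr\rVert_2^2=-\frac12\sum_{i\ne i'}a_ia_{i'}\norm{x_i-x_{i'}}_2^2\le\frac\rho2\sum_ia_i^2+\frac1{2T}\Bigl(\sum_i|a_i|\Bigr)^2\le3\sum_ia_i^2.\]
Fix $l$ and take $a_i=x_i(l)-\bar x(l)$. Then $\sum_ia_i^2=\langle w_l,\sum_ia_ix_i\rangle$, so the Cauchy--Schwarz inequality and (P1) give $\sum_ia_i^2\le3n/k$. Consequently, each index lies in at most $300n/k\le s$ of the sets
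\[D_i\coloneqq\left\{l\in[N]\colon|x_i(l)-\bar x(l)|>\tfrac1{10}\right\}.\]

\smallskip\noindent\emph{Step 3: choosing the pair.}
Discard every $i$ for which $D_i$ meets $C\cup A(\bar x)$. This removes at most $2s^2=o(T)$ values of $i$.

Let $\Omega=\bigcup_{i,i'}A(x_i-x_{i'})$, so that $|\Omega|\le Ts/2\le n$ by (P2). Let $\mathcal E$ consist of all singletons in $\Omega$ and all edges of $G_1,\ldots,G_d$ contained in $\Omega$. By (P3) and \eqref{eq:sizes},
\[|\mathcal E|\le(1+4b_d)|\Omega|\le Ts^2.\]
Each member of $\mathcal E$ meets at most $3s$ of the sets $D_i$. Thus there are at most $9Ts^4=o(T^2)$ pairs $\{i,i'\}$ such that some member of $\mathcal E$ meets both $D_i$ and $D_{i'}$. Choose a pair $i\ne i'$ that is not of this kind, with neither value discarded. Put $x=x_i$, $y=x_{i'}$, and $z=x-y$.

\smallskip\noindent\emph{Step 4: the spikes of $z$.}
Let $l\in A(z)\subset\Omega$. Then $|z(l)|>\sqrt2(1-2\delta)>1.4$, so $l\in D_i\cup D_{i'}$. Since $\{l\}\in\mathcal E$, it lies in exactly one of these sets, and by symmetry we may assume that $l\in D_i$.

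As $i$ was not discarded, $l\notin C\cup A(\bar x)$. From $l\notin D_{i'}$ and \eqref{eq:centroid}, we get $|y(l)|\le0.2$. Hence $|x(l)|>1.2$, and so $l\in A(x)$. This proves that $A(z)\cap D_i\subset A(x)$. Moreover, $l\notin C=C(x)$ implies $|x(l)|<H$, so $|z(l)|\le H+1$.

Finally, consider an edge of any $G_j$ that contains $l$ and is contained in $A(z)$. It belongs to $\mathcal E$ and meets $D_i$, so it misses $D_{i'}$. It is therefore contained in $A(z)\cap D_i\subset A(x)$. If $l$ were critical in $A(z)$, it would thus be critical in $A(x)$, contradicting $l\notin C(x)$.
\end{proof}

\begin{lemma}\label{lem:short}
If $S$ is $H$-confined, then there are distinct $x,y\in S$ with
\[\norm{x-y}_X\le(d+2)(\sqrt2+2\delta)+(2+d\delta)(H+1).\]
\end{lemma}

\begin{proof}
Take $z=x-y$ from Lemma~\ref{lem:pair} and let $Z=A(z)$. Then $|z(l)|\le\sqrt2+2\delta$ outside $Z$ and $|z(l)|\le H+1$ on $Z$. Since $\norm{z}_2$ is below the claimed bound and every tower has weight $d+2$, it is enough to show that $Z$ has weight at most $2+d\delta$ in every tower $(I_0,\ldots,I_d)$. Write $I_0=\{o\}$, and call a level $j\ge2$ \emph{occupied} if $|Z\cap I_j|\ge\delta b_j$. The unoccupied levels $j\ge2$ contribute at most $(d-1)\delta$ in total. For the other levels, there are three cases.

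\smallskip\noindent\emph{Case 1: some level is occupied.}
Let $j$ be the last occupied level. Every index in $I_0\cup\dots\cup I_{j-1}$ has at least $\delta b_j$ neighbors in $Z$ in the graph $G_j$. No index is critical in $Z$, so $Z$ misses $I_0\cup\dots\cup I_{j-1}$. The remaining contribution comes from $I_j$ and is at most $1$.

\smallskip\noindent\emph{Case 2: no level is occupied and $o\notin Z$.}
The remaining contribution comes from $I_1$ and is at most $2$.

\smallskip\noindent\emph{Case 3: no level is occupied and $o\in Z$.}
Since $o$ is not critical in $Z$, fewer than $\delta b_1$ pairs of the star are contained in $Z$. Hence $|Z\cap I_1|\le(1+\delta)b_1$, and the star contributes at most $2+\delta$.
\end{proof}

\subsection{Comparing the two distances}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $d=\lceil100/\eps\rceil$, and let $X$ be the space of Section~\ref{sec:construction}. Suppose that $X$ contains a set of distortion at most $\sqrt2-\eps$ with at least $n^{2n/L}$ points. By Lemma~\ref{lem:separated}, it also contains a separated set $S$ of distortion at most $\sqrt2-\eps$ with $|S|\ge e^M$.

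By \eqref{eq:base}, we can write the diameter of $S$ as $\Delta=\Delta_0+3h$ with $h\ge0$. Set $H=h+3$. Since $\Delta<\Delta_0+3(H-2)$, Lemma~\ref{lem:long} shows that $S$ is $H$-confined. Recalling that $\delta=d^{-2}$ and $d\ge100$, Lemma~\ref{lem:short} now gives distinct $x,y\in S$ with
\[\norm{x-y}_X\le(d+2)(\sqrt2+2\delta)+2.01(h+4)\le\sqrt2(d+8)+2.01h.\]
We have $\Delta_0\ge2(d-2)$ and $3/2.01>\sqrt2$, so the distortion of $S$ is at least
\[\frac{2(d-2)+3h}{\sqrt2(d+8)+2.01h}\ge\sqrt2\cdot\frac{d-2}{d+8}>\sqrt2-\frac{15}d>\sqrt2-\eps.\]
This is a contradiction. Therefore
\[e_{\sqrt2-\eps}(X)<n^{2n/L}\le\exp\left(n^{1-1/(200d)}\right),\]
and the theorem holds with $c=10^{-5}$.
\end{proof}

\section{Proof of existence}\label{sec:existence}
It remains to find vectors and (hyper)graphs satisfying (P1)--(P5). Let $w_l=g_l/\sqrt{2k}$, where $g_1,\ldots,g_N$ are standard Gaussian vectors in $\R^n$. Include each possible edge in $G_j$ with probability $p_j$. All of these choices are independent.

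We use the Chernoff bound in the following form: a binomial variable with mean $\mu$ is at most $\mu/2$ with probability at most $e^{-\mu/8}$. We also need one Gaussian estimate.

\begin{lemma}\label{lem:gaussian}
Let $P\subset\B$ be a fixed set of $\lceil N^{1-\delta}\rceil$ points with pairwise Euclidean distances at least $r=\sqrt2(1-2\delta)-2/n$. Then, for each $l$, we have $\max_{x\in P}x(l)\ge1-\frac72\delta$ with probability at least $3/4$.
\end{lemma}

\begin{proof}
Let $(\gamma_x)_{x\in P}$ be independent standard Gaussian variables. The increments of the process $(\langle g_l,x\rangle)_{x\in P}$ have variances at least as large as those of $(r\gamma_x/\sqrt2)_{x\in P}$. By the Sudakov--Fernique inequality \cite[Section~3.3]{LT}, its expected maximum is at least as large as well. Since $\E\max_x\gamma_x\sim\sqrt{2\log|P|}$, we get
\[\E\max_{x\in P}x(l)\ge(1-2\delta)\sqrt{1-\delta}-o(1)\ge1-3\delta.\]
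The maximum is a $(2k)^{-1/2}$-Lipschitz function of $g_l$, so its variance is at most $1/(2k)$ by the Gaussian Poincar\'e inequality. Chebyshev's inequality finishes the proof.
\end{proof}

\begin{lemma}\label{lem:existence}
With probability $1-o(1)$, properties \textup{(P1)--(P5)} all hold.
\end{lemma}

\begin{proof}
\emph{Property \textup{(P1)}.}
The event $\norm{g_l}_2^2>2n$ has probability at most $(2/e)^{n/2}$, and $N=e^{o(n)}$. A union bound applies.

For (P2) and (P5), fix a Euclidean $(1/n)$-net $\mathcal N\subset\B$ with $|\mathcal N|\le(3n)^n$. When (P1) holds, rounding a point $x\in\B$ to the net changes each $x(l)$ by at most $n^{-1/2}$.

\smallskip\noindent\emph{Property \textup{(P2)}.}
By rounding, it is enough to prove (P2) for points of $\mathcal N$, with $\delta/2$ in place of $\delta$ in the definition of a spike. If $\norm{z}_2\le2$, then
\[\Pr\left(|z(l)|>\norm{z}_2+\delta/2\right)\le2e^{-k(1+\delta/4)^2}\le2N^{-1-\delta/2}.\]
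Fix $x_1,\ldots,x_m\in\mathcal N$. An index is such a spike for some $x_i-x_{i'}$ with probability at most $m^2N^{-1-\delta/2}\le N^{-1-\delta/3}$, independently of the other indices. The probability that this happens for at least $u=\lceil ms/2\rceil$ indices is at most
\[N^uN^{-(1+\delta/3)u}\le\exp\left(-\tfrac16\delta mn\log^2n\right).\]
Multiplying by the at most $(3n)^{mn}$ choices of points and summing over $m$ gives $o(1)$.

\smallskip\noindent\emph{Property \textup{(P3)}.}
Fix $j$ and $1\le u\le n$, and let $v=2ub_j/L^2$, which is an integer. By \eqref{eq:sizes}, $u^3\le p_j^{-1/4}$. Hence the probability that some set of $u$ indices contains $v$ edges of $G_j$ is at most
\[N^u(u^3p_j)^v\le N^up_j^{3v/4}=N^{-u/2}.\]
The sum over $j$ and $u$ is $o(1)$.

\smallskip\noindent\emph{Property \textup{(P4)}.}
For fixed $o,U,U'$, the number of pairs that give an edge is binomial with mean $p_1R^2$. By \eqref{eq:sizes}, $p_1R\ge1/p_1\ge\exp(n^{9/10})$, so half of this mean exceeds $4sR$. The probability that (P4) fails is therefore at most $N^{2R+1}\exp(-p_1R^2/8)=o(1)$.

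\smallskip\noindent\emph{Property \textup{(P5)}.}
By passing to subsets and rounding, it is enough to treat sets $P,P'\subset\mathcal N$ as in Lemma~\ref{lem:gaussian}, with $\frac72\delta$ in place of $4\delta$. Fix such sets, along with $j$ and $F$. By Lemma~\ref{lem:gaussian} applied to $P$ and $-P'$, an index $l\notin F$ satisfies both inequalities with probability at least $1/2$. Independently, it is adjacent to all of $F$ with probability
\[p_j^{|F|}\ge N^{-3L^2b_{j-1}/b_j}=N^{-3/L}.\]
These events are independent for different $l\notin F$. The number of suitable indices is thus binomial with mean at least $\frac14N^{1-3/L}\ge N^{1-\delta/2}$, and it is at most $n$ with probability at most $\exp(-N^{1-\delta/2}/8)$. The number of choices of $j,F,P,P'$ is at most
\[d(N+1)^n(3n)^{2n\lceil N^{1-\delta}\rceil}=\exp\left(o(N^{1-\delta/2})\right),\]
so a final union bound completes the proof.
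\end{proof}

\section{Proof of the lower bound}\label{sec:lower}
In this section, $X$ is an arbitrary $n$-dimensional normed space, and $\sigma_i,\sigma_i'$ denote independent uniform random signs. We use three standard results.
\begin{itemize}
\item The Dvoretzky--Rogers lemma \cite{DR}: there is a Euclidean norm on $X$ that dominates $\norm{\cdot}$ and has $\lfloor n/2\rfloor$ orthonormal vectors $u_i$ with $\norm{u_i}\ge1/4$.
\item The contraction principle \cite[Theorem~4.12]{LT}: for a bounded set $V\subset\R^m$,
\[\E\sup_{v\in V}\Bigl|\sum_i\sigma_i|v_i|\Bigr|\le2\,\E\sup_{v\in V}\Bigl|\sum_i\sigma_iv_i\Bigr|.\]
\item Talagrand's concentration inequality \cite[Section~4.2]{Ledoux}: if $\xi$ has independent coordinates in $[-1,1]$ and $\Phi$ is convex and $\lambda$-Lipschitz, then $\Pr(|\Phi(\xi)-\E\Phi(\xi)|>u)\le C_0e^{-c_0u^2/\lambda^2}$, where $C_0,c_0>0$ are absolute constants.
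\end{itemize}

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
Fix $\eta>0$, sufficiently small in terms of $\alpha$. Define the \emph{width} of a finite family of vectors to be the largest norm of a sum of these vectors with coefficients in $[-1,1]$. Let $y_i=4u_i$, so that $\norm{y_i}\ge1$. For $I\subset\{1,\ldots,\lfloor n/2\rfloor\}$, the width of $(y_i)_{i\in I}$ is
\[W(I)=\sup_{\norm{f}_*\le1}\sum_{i\in I}|f(y_i)|\le4\sqrt n.\]
Choose a nonempty $I$ minimizing $W(I)/|I|^{2/3}$, and write $m=|I|$ and $W=W(I)$. Comparing with the full index set and using $W\ge1$, we find that $m=\Omega(n^{1/4})$.

Let $I'\subset I$ with $|I'|\ge0.9m$, and put $E=\E\norm{\sum_{i\in I'}\sigma_iy_i}$. By the contraction principle, there are signs for which $\bigl|\sum_{i\in I'}\sigma_i|f(y_i)|\bigr|\le2E$ whenever $\norm{f}_*\le1$. The larger sign class $J$ then satisfies $|J|\ge0.45m$ and $W(J)\le W/2+E$. The choice of $I$ gives $W(J)\ge0.45^{2/3}W\ge0.58W$. Hence
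\begin{equation}\label{eq:average}
\E\Bigl\lVert\sum_{i\in I'}\sigma_iy_i\Bigr\rVert\ge0.08W\qquad\text{whenever }I'\subset I\text{ and }|I'|\ge0.9m.
\end{equation}
Let $t=\lceil\sqrt m\rceil$, and take a maximal collection of disjoint sets $J\subset I$ with $|J|\le t$ and $W(J)\ge\eta W$. There are two cases.

\smallskip\noindent\emph{Case 1: the collection has at least $m/(10t)$ members.}
For each member, take a sum attaining its width and divide by $\eta W$. This gives $\Omega(n^{1/8})$ vectors of norm at least $1$, forming a family of width at most $1/\eta$.

From $a^2$ vectors of norm at least $1$ and width at most $\kappa$, one obtains $a$ such vectors of width at most $\sqrt\kappa$. Indeed, split them into $a$ groups of size $a$. Either some group has width at most $\sqrt\kappa$, or we can take an extremal sum from each group and divide it by $\sqrt\kappa$. After a number of repetitions depending only on $\eta$, we have at least $n^{c(\eta)}$ vectors $v_i$ of norm at least $1$ and width at most $1+\eta$, where $c(\eta)>0$.

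If $v$ is a sum of the vectors other than $v_i$ with coefficients in $[-1,1]$, then $\norm{v_i+v}\ge2\norm{v_i}-\norm{v_i-v}\ge1-\eta$. The signed sums $\sum_i\pm v_i$ therefore form a set of at least $2^{n^{c(\eta)}}$ points with distortion at most $(1+\eta)/(1-\eta)\le\alpha$.

\smallskip\noindent\emph{Case 2: the collection has fewer than $m/(10t)$ members.}
Let $I'$ be the part of $I$ that the collection does not cover. Then $|I'|\ge0.9m$, and $W(J)<\eta W$ for all $J\subset I'$ with $|J|\le t$. For $\norm{f}_*\le1$, let $a_f$ be the vector $(f(y_i))_{i\in I'}$ with its $t$ entries of largest absolute value replaced by zero. The absolute values of the removed entries sum to less than $\eta W$. Also $\norm{a_f}_1\le W$ and $\norm{a_f}_\infty\le W/t$, so $\norm{a_f}_2\le W/\sqrt t$. Thus $\Phi(\xi)=\sup_f\langle a_f,\xi\rangle$ is convex and $(W/\sqrt t)$-Lipschitz, and on $[-1,1]^{I'}$ it differs from $\norm{\sum_i\xi_iy_i}$ by at most $\eta W$.

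Take $\xi_i=(\sigma_i-\sigma_i')/2$ and $\mu=\E\norm{\sum_i\xi_iy_i}$. Jensen's inequality and \eqref{eq:average} give $\mu\ge0.04W$. By Talagrand's inequality, $\norm{\sum_i\xi_iy_i}$ is within $3\eta W$ of $\mu$ except with probability at most $C_0e^{-c_0\eta^2t}$. Now sample $\lfloor e^{c_0\eta^2t/3}\rfloor$ independent copies of $\frac12\sum_{i\in I'}\sigma_iy_i$. By a union bound over pairs, with positive probability they are distinct and have distortion at most
\[\frac{0.04+3\eta}{0.04-3\eta}\le\alpha.\]
Since $t=\Omega(n^{1/8})$, the theorem follows.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AM} N.~Alon and V.~D.~Milman, \emph{Embedding of $\ell_\infty^k$ in finite dimensional Banach spaces}, Israel J. Math. \textbf{45} (1983), 265--280.

\bibitem{ABV} J.~Arias-de-Reyna, K.~Ball, and R.~Villa, \emph{Concentration of the distance in finite dimensional normed spaces}, Mathematika \textbf{45} (1998), 245--252.

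\bibitem{BB} J.~Bastero and J.~Bernu\'es, \emph{Applications of deviation inequalities on finite metric sets}, Math. Nachr. \textbf{153} (1991), 33--41.

\bibitem{BBK} J.~Bastero, J.~Bernu\'es, and N.~Kalton, \emph{Embedding $\ell_\infty^n$-cubes in finite dimensional $1$-subsymmetric spaces}, Rev. Mat. Univ. Complut. Madrid \textbf{2} (1989), 47--52.

\bibitem{BPS} J.~Bastero, A.~Pe\~na, and G.~Schechtman, \emph{Embedding $\ell_\infty^n$-cubes in low dimensional Schatten classes}, Geometric Aspects of Functional Analysis, Oper. Theory Adv. Appl., vol.~77, Birkh\"auser, 1995.

\bibitem{Chalmers} L.~R.~Chalmers, \emph{Kusner's conjecture on equilateral sets is false}, arXiv:2608.14013 (2026).

\bibitem{DR} A.~Dvoretzky and C.~A.~Rogers, \emph{Absolute and unconditional convergence in normed linear spaces}, Proc. Nat. Acad. Sci. U.S.A. \textbf{36} (1950), 192--197.

\bibitem{Erdos} P.~Erd\H{o}s, \emph{Graph theory and probability}, Canad. J. Math. \textbf{11} (1959), 34--38.

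\bibitem{FL} Z.~F\"uredi and P.~A.~Loeb, \emph{On the best constant for the Besicovitch covering theorem}, Proc. Amer. Math. Soc. \textbf{121} (1994), 1063--1073.

\bibitem{GXZ} H.-J.~Ge, Z.~Xu, and Y.~Zhou, \emph{Kusner's conjecture: Exact values and linear bounds}, arXiv:2606.03987 (2026).

\bibitem{Gluskin} E.~D.~Gluskin, \emph{Diameter of the Minkowski compactum is approximately equal to $n$}, Funct. Anal. Appl. \textbf{15} (1981), 57--58.

\bibitem{Guy} R.~K.~Guy, \emph{An olla-podrida of open problems, often oddly posed}, Amer. Math. Monthly \textbf{90} (1983), 196--200.

\bibitem{James} R.~C.~James, \emph{Uniformly non-square Banach spaces}, Ann. of Math. (2) \textbf{80} (1964), 542--550.

\bibitem{Ledoux} M.~Ledoux, \emph{The concentration of measure phenomenon}, Math. Surveys Monogr., vol.~89, American Mathematical Society, 2001.

\bibitem{LT} M.~Ledoux and M.~Talagrand, \emph{Probability in Banach spaces}, Springer, 1991.

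\bibitem{OR} M.~I.~Ostrovskii and B.~Randrianantoanina, \emph{Metric spaces admitting low-distortion embeddings into all $n$-dimensional Banach spaces}, Canad. J. Math. \textbf{68} (2016), 876--907; arXiv:1412.7670.

\bibitem{Swanepoel} K.~J.~Swanepoel, \emph{A problem of Kusner on equilateral sets}, Arch. Math. (Basel) \textbf{83} (2004), 164--170.

\bibitem{Talagrand} M.~Talagrand, \emph{Embedding of $\ell_k^\infty$ and a theorem of Alon and Milman}, Geometric Aspects of Functional Analysis, Oper. Theory Adv. Appl., vol.~77, Birkh\"auser, 1995.

\bibitem{Xiong} N.~Xiong, \emph{Kusner's conjecture is false for $p>4$}, arXiv:2609.14794 (2026).

\end{thebibliography}

\end{document}
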